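\documentclass[11pt,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\G}{\mathscr G}
\newcommand{\Gb}{\overline{\mathscr G}}
\newcommand{\A}{\mathscr A}
\newcommand{\T}{\mathscr T}
\newcommand{\D}{\mathscr D}
\newcommand{\Fil}{\mathcal F}
\newcommand{\Ker}{\mathcal K}
\newcommand{\Kb}{\overline{\mathbf K}}
\newcommand{\Nb}{\overline N}
\newcommand{\Rb}{\overline R}
\newcommand{\db}{\bar\delta}
\newcommand{\HH}{\mathrm H}
\newcommand{\HMW}{\mathrm H_{\mathrm{MW}}}
\newcommand{\aBra}[1]{\langle #1\rangle}
\DeclareMathOperator{\Cor}{Cor}
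\DeclareMathOperator{\coLie}{coLie}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\sgn}{sign}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\im}{Im}

\title[Motivic cohomology and multiple polylogarithms]{Motivic cohomology of algebraically closed fields and multiple polylogarithms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Goncharov's conjectural description of the rational motivic cohomology of $\C$ by explicit generators and relations, in the form given to it by Kupers, Rudenko and Sierra, is equivalent to the Beilinson--Soul\'e vanishing conjecture. Under this vanishing we obtain, over every algebraically closed field of characteristic zero, a description of rational $K$-theory, of mixed Tate motives, and of the rational Milnor--Witt motivic cohomology of complements of hyperplane arrangements.
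\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a field of characteristic zero and let $U\subset\mathbb A^N_F$ be the complement of finitely many hyperplanes. Peng \cite{Peng}, extending work of Chatzistamatiou \cite{Cha}, gave generators and relations for the Milnor--Witt motivic cohomology of $U$ as an algebra over that of $F$. The remaining unknown is the coefficient ring. Beilinson, Goncharov, Schechtman and Varchenko \cite{BGSV} proposed that, rationally, this ring can itself be described by configurations of hyperplanes, and Goncharov \cite{Gon95} formulated the proposal in terms of polylogarithms.

We use the explicit form of the conjecture found by Kupers, Rudenko and Sierra \cite{KRS1}. Their \emph{Goncharov Lie coalgebra} $\G(F)=\bigoplus_{n\ge1}\G_n(F)$ is the $\Q$-vector space generated in weight $n$ by \emph{correlators} $\Cor(x_0,\dots,x_n)$, with $x_i\in F$ not all equal, subject to the following relations:
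\begin{enumerate}
\item invariance under translation of all the $x_i$;
\item invariance under cyclic permutations;
\item $\sum_\pi\Cor(x_0,x_{\pi(1)},\dots,x_{\pi(n)})=0$, summed over the shuffles of $(1,\dots,k)$ with $(k+1,\dots,n)$, for $0<k<n$;
\item the \emph{decomposition relations}
\[
\Cor(x_0,\dots,x_n)-\Cor(y_0,\dots,y_n)=\sum_{\iota\in T(n)}\sgn(\iota)\Cor\Bigl(0,\frac{x_{e_1}}{y_{e_1}},\dots,\frac{x_{e_n}}{y_{e_n}}\Bigr).
\]
\end{enumerate}
Here $T(n)$ is an explicit finite set of sequences $\iota=(e_1,\dots,e_n)$, each listing the edges of a spanning tree on $\{0,\dots,n\}$. We write $x_e=x_i-x_j$ for $e=(i,j)$, and terms with a zero denominator are omitted. For distinct $x_i$, the cobracket is
\begin{equation}\label{cobracket}
\delta\Cor(x_0,\dots,x_n)=\sum_{j=0}^n\sum_{i=1}^{n-1}\Cor(x_j,\dots,x_{j+i})\wedge\Cor(x_j,x_{j+i+1},\dots,x_{j+n}),
\end{equation}
with indices modulo $n+1$. Let $\HH^i(\G(F))_n$ be the cohomology of the complex
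\[
\G_n(F)\to(\Lambda^2\G(F))_n\to\dots\to\Lambda^nF^\times_\Q
\]
placed in degrees $1,\dots,n$. Conjecturally it is the motivic cohomology $\HH^{i,n}(F,\Q)$ \cite[Conjecture A.b]{KRS1}. For $i\le0$ this says that the Beilinson--Soul\'e vanishing conjecture holds. Our main result is that, for algebraically closed fields, this vanishing is the only obstruction.

\begin{theorem}\label{main}
The following statements are equivalent.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\HH^{i,n}(\C,\Q)=0$ whenever $i\le0<n$.
\item For every algebraically closed field $F$ of characteristic zero, there is an isomorphism of bigraded algebras
\[
\bigoplus_{i,n}\HH^i(\G(F))_n\cong\bigoplus_{i,n}\HH^{i,n}(F,\Q).
\]
\end{enumerate}
When they hold, the isomorphism is induced by a natural equivalence of graded $E_\infty$-algebras.
\end{theorem}

\begin{corollary}\label{cor}
Assume \textup{(i)}, and let $F$ be algebraically closed of characteristic zero. Then
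\[
K_m(F)_\Q\cong\bigoplus_n\HH^{2n-m}(\G(F))_n,
\]
and the rational mixed Tate motives over $F$ are the finite-dimensional graded comodules over $\G(F)$.
\end{corollary}

The description of motivic cohomology by such complexes was known for $i=n$, for $n=2$ by Suslin \cite{Sus}, for $i=n-1$ by Bolbachan \cite{Bol}, and for $n=3$, given the vanishing in weight $2$, by \cite[Theorem B]{KRS1}. In all weights it was known for number fields \cite{KRS2}. We do not prove (i), and we do not know whether (i) implies (ii) for fields which are not algebraically closed. The proof in weight $n$ uses (i) only in weights at most $n$.

The starting point is the vanishing theorem of Galatius, Kupers and Randal-Williams \cite{GKRW}. It yields a map from motivic cohomology to correlators, and the difficulty is to show that this map misses nothing. What it misses is constant in families parametrized by a rational curve, by a generalization of the Rogers identity for the dilogarithm (compare \cite{Woj}). To deform a given class we separate weights by distribution relations, an idea of Charlton, Gangl, Radchenko and Rudenko \cite{CGRR}, see also \cite{CRR}. This requires roots of many functions, so the deformation lives on a curve of large genus. The main point, in Section~\ref{sec:rigidity}, is that the cocycles which occur split into pieces, each of which needs a cover branched at only two points. The argument therefore never leaves rational curves. In the last section we return to hyperplane arrangements.

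\subsection*{Conventions}
All fields have characteristic zero. From now on, $F$ is algebraically closed and $E$ is arbitrary. Lie coalgebras are positively graded and defined over $\Q$. We write $C(\mathfrak l)$ for the Chevalley--Eilenberg algebra of $\mathfrak l$, and call the elements of $\HH^1(\mathfrak l)=\ker\delta$ \emph{primitive}. We use freely the equivalence between such Lie coalgebras and connected graded commutative Hopf algebras, which preserves cohomology. For a graded vector space $V$, let $\Sh(V)$ be the Hopf algebra of words in $V$, with the shuffle product and deconcatenation $\Delta$. Its space of indecomposables is the cofree Lie coalgebra $\coLie(V)$.

\section{The Goncharov Lie coalgebra}

In this section we recall the results that we use. For a commutative ring $\Lambda$, block sum makes
\[
R(\Lambda)=\bigoplus_{n\ge0}C_*(\mathrm{BGL}_n(\Lambda);\Q)
\]
a graded $E_\infty$-algebra. We write $\cot$ for derived indecomposables.

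\begin{theorem}[{\cite{GKRW}, \cite[Theorem C]{KRS1}}]\label{krs}
For a field $E$, we have $\pi_d\cot(R(E))_n=0$ if $d\le2n-2$ and $(n,d)\ne(1,0)$. The Lie coalgebra $\bigoplus_n\pi_{2n-1}\cot(R(E))_n$ is naturally isomorphic to $\G(E)$. Moreover $a\mapsto\Cor(0,a)$ identifies $E^\times_\Q$ with $\G_1(E)$.
\end{theorem}

We put $\Cor(x,\dots,x)=0$. For $n\ge2$, the shuffle relations give $\Cor(1,0,\dots,0)=0$. The decomposition relation for $x=ay$ then shows that correlators of weight $n\geq2$ are invariant under scaling.

Following \cite{Gon19,CMRR}, let $\A_n(E)$ be generated by symbols $\aBra{x_0,\dots,x_n}$, subject only to translation and cyclic invariance, $\aBra{0,\dots,0}=0$, $\aBra{1,0,\dots,0}=0$, scaling invariance if $n\ge2$, and $\aBra{0,ab}=\aBra{0,a}+\aBra{0,b}$ for $a,b\neq0$. Formula \eqref{cobracket}, applied to \emph{all} tuples, makes $\A(E)$ a Lie coalgebra. Its terms correspond to the cuts of a polygon through one vertex and one edge. There is a linear surjection $q:\A(E)\to\G(E)$. We write $D(x,y)\in\A_n(E)$ for the difference of the two sides of the decomposition relation. The \emph{symbol} on $\A(E)$ or $\G(E)$ is the unique map of graded Lie coalgebras to $\coLie(E^\times_\Q)$ which is the identity in weight one.

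For $c\in\mathbb P^1(E)$ there is a specialization $\spe_c:\A(E(t))\to\A(E)$. In weight one it takes the leading coefficient with respect to $t-c$ or $1/t$. In weight $n\ge2$, we normalize a tuple by an affine transformation so that it is regular at $c$ and its values are not all equal, and then evaluate.

\begin{lemma}\label{sp}
The map $\spe_c$ commutes with $\delta$. If $v_c:\A_1(E(t))\to\Q$ is the valuation, extended by zero in higher weights, then $(\spe_c\otimes v_c)\delta=0$.
\end{lemma}

\begin{proof}
Consider a normalized tuple, and a string $x_i,\dots,x_j$ of consecutive entries with the same value at $c$. It occurs as a factor in two terms of \eqref{cobracket}, the cuts through $x_i$ and through $x_j$. These have opposite signs, and their other factors have the same specialization. They therefore cancel in both computations. In every remaining term, both factors are normalized.
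\end{proof}

An identity between correlators over an extension $F'$ of $F$ follows from finitely many relations. It is thus defined over a finitely generated $F$-subalgebra in which all the nonzero differences involved are units, and it can be evaluated at every $F$-point of this algebra. We call this \emph{spreading out}.

\begin{lemma}\label{inj}
The map $\G(F)\to\G(F')$ is injective. If $F_1,F_2\subset F'$ are algebraically closed and algebraically independent over $F$, then $\G(F_1)\cap\G(F_2)=\G(F)$.
\end{lemma}

\begin{proof}
The first claim follows by spreading out. For the second, spread out over $F_1$ and choose an $F_1$-point which sends the finitely many entries from $F_2$ into $F$. Such a point exists because the $F$-points of an $F$-variety remain dense over $F_1$.
\end{proof}

We also need the following dual form of the Shirshov--Witt theorem. We identify $\Sh(V)_+$ with $\Sh(V)\otimes V$ by splitting off the last letter.

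\begin{lemma}\label{hopf}
Let $\mathfrak l$ be a graded quotient of $\coLie(V)$, and let $\tau:\Sh(V)\to\mathfrak l$ be the projection, with $\tau(1)=0$. Then $\mathfrak l$ has cohomological dimension at most one. The space
\[
\Ker=\{\phi\in\Sh(V)\mid(\tau\otimes1)\Delta\phi=0\}
\]
is a subalgebra, and there is an exact sequence
\[
0\to\Ker_+\to\Ker\otimes V\xrightarrow{\tau}\HH^1(\mathfrak l)\to0.
\]
\end{lemma}

\begin{proof}
If $B\to H$ is a surjection of connected graded Hopf algebras, then $B$ is cofree as a left $H$-comodule \cite[Theorem 4.7]{MM}. Hence
\[
0\to\Q\to\Sh(V)\to\Sh(V)\otimes V\to0
\]
is an injective resolution over the Hopf algebra of $\mathfrak l$. The invariants of $\Sh(V)$ are $\Ker$, and the claims follow.
\end{proof}

\section{Basic structure over the line}

Let $K=F(t)$. We identify $K^\times_\Q/F^\times_\Q$ with $\Q[F]$ by taking divisors, and put $W=\coLie(\Q[F])$. The symbol modulo constants is a map $\sigma:\A(K)\to W$. Induction using \eqref{cobracket} gives
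\[
\sigma\aBra{t,a_1,\dots,a_n}=[a_1|\cdots|a_n]\qquad(a_i\in F).
\]
By the shuffle relations, $I_c[a_1|\cdots|a_n]=\Cor(c,a_1,\dots,a_n)$ defines a linear map on $W$.

\begin{proposition}\label{line}
\begin{enumerate}
\item The map $q:\A(F)\to\G(F)$ commutes with $\delta$.
\item For $X\in\A(K)$ and $c\in F$, we have $q\spe_cX=q\spe_\infty X+I_c\sigma X$.
\item We have $\G(K)=\G(F)\oplus I_tW$, and $\G(K)\to\G(\overline K)$ is injective.
\end{enumerate}
\end{proposition}

\begin{proof}
Assertions (1) and (2) are clear in weight one. Let $n\ge2$. We first consider \emph{linear families} $\aBra{x+ty}$, with $x,y\in F^{n+1}$. We claim that
\begin{equation}\label{linsym}
\sigma\aBra{x+ty}=\sum_{\iota\in T(n)}\sgn(\iota)\,[-x_{e_1}/y_{e_1}|\cdots|-x_{e_n}/y_{e_n}],
\end{equation}
terms with a zero denominator being omitted. Iterating \eqref{cobracket} shows that the left side is given by a universal sum of this kind. To compare the two sums, we may take $x$ and $y$ generic. Then all tuples in the decomposition relation for $(x+ty,y)$ have distinct entries, and taking its symbol in $\G$ gives \eqref{linsym}.

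The decomposition relation for $(x+cy,y)$ now says that (2) holds for linear families. (If $y$ or $x+cy$ has all entries equal, the family is constant up to an affine transformation and (2) is trivial.)

We prove (1) and (2) by induction on $n$, for all $F$, together with the assertion
\begin{equation}\label{theta}
\sigma X=0\quad\Longrightarrow\quad\theta(X):=(q\spe_\infty\otimes\sigma)\delta X=0.
\end{equation}
Let $X\in\A_n(K)$ satisfy $\sigma X=0$, so that $(\sigma\otimes\sigma)\delta X=0$. In lower weights $\theta$ factors through $\sigma$. Applying $q\spe_\infty\otimes\sigma\otimes\sigma$ to the co-Jacobi identity therefore gives $(1\otimes\delta)\theta(X)=0$. Thus $\theta(X)=\sum_a\theta_a\otimes[a]$. By (2) in weight $n-1$ and Lemma~\ref{sp},
\[
\theta_a=(q\spe_\infty\otimes v_a)\delta X=(q\spe_a\otimes v_a)\delta X=0.
\]
This proves \eqref{theta}. Using (2) in lower weights again, we deduce that $(q\otimes q)\delta\spe_cX$ does not depend on $c\in\mathbb P^1(F)$.

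Apply this to $X=D(x+ty,y)$, which satisfies $\sigma X=0$ by \eqref{linsym}, and $\spe_\infty X=0$. We obtain $(q\otimes q)\delta D(x,y)=0$. Given $y$, we can choose $x$ so that all terms of $D(x,y)$ other than $\aBra y$ have distinct entries. Since (1) holds for such terms, it holds for $\aBra y$. In particular, the symbol of $D(x,y)$ vanishes over any field.

We turn to (2). Let $\mathcal L\subset\A_n(K)$ be spanned by the linear families. For $c\in\mathbb P^1(F)$, let $\mathcal Z_c$ consist of the $X$ such that $\sigma X=0$ and $q\spe_bX=0$, both for $b=c$ and for almost all $b$. We claim that
\begin{equation}\label{reduction}
\A_n(K)=\mathcal L+\mathcal Z_c.
\end{equation}
After a M\"obius transformation, which preserves $\mathcal L$, we may take $c=\infty$. An element $D(x,y)\in\A_n(K)$ lies in $\mathcal Z_\infty$ as soon as $q\spe_\infty D(x,y)=0$.

Let $x$ be a tuple of polynomials whose differences have maximal degree $d\ge2$, translated so that $x_0=0$. Let $y$ be the tuple of coefficients of $t^d$. Then $\spe_\infty D(x,y)=0$, so we are reduced to tuples $x=(0,P_1,\dots,P_n)$ with all $P_i$ monic of degree $d$. Choose a root $b_i$ of $P_i$ and put $y=(0,t-b_1,\dots,t-b_n)$. All the ratios $x_e/y_e$ are polynomials of degree less than $d$. By induction on $d$, it remains to show that $q\spe_\infty D(x,y)=0$, that is,
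\begin{equation}\label{limit}
\sum_\iota\sgn(\iota)\Cor(0,w_{e_1},\dots,w_{e_n})=0.
\end{equation}
Here $w_e=1$ if $e$ contains $0$, and $w_e=-p_e/b_e$ otherwise, where $p_i$ is the coefficient of $t^{d-1}$ in $P_i$.

Introduce a variable $s$, and put $x'_0=0$ and $x'_i=t-b_i+s(p_i+b_i)$. The specialization of $D(x',y)$ at $t=\infty$ is
\[
-\sum_\iota\sgn(\iota)\aBra{-1/s,\,w_{e_1}-1,\dots,w_{e_n}-1}\in\A_n(F(s)),
\]
and its symbol vanishes. Hence $\sum_\iota\sgn(\iota)[w_{e_1}-1|\cdots|w_{e_n}-1]=0$ in $W$. Applying $I_{-1}$ gives \eqref{limit}, and \eqref{reduction} follows.

Since (2) holds on $\mathcal L$, it follows from \eqref{reduction} that $q\spe_cX$ is independent of $c$ whenever $\sigma X=0$. Subtracting from an arbitrary $X$ a combination of elements $\aBra{t,a_1,\dots,a_n}$ with the same image in $W$, we obtain (2).

Finally, the proof of \eqref{reduction} used only decomposition relations. So $\G(K)$ is spanned by linear families, hence by $\G(F)$ and $I_tW$. By Lemma~\ref{inj} and the symbol, $\G(F)\oplus W$ injects into $\G(\overline K)$.
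\end{proof}

In particular \eqref{cobracket} holds for all tuples over $F$ and over $K$. Moreover, if $X\in\A(K)$ vanishes in $\G(\overline K)$, then $q\spe_cX=0$ for \emph{every} $c$.

\section{Relations among multiple polylogarithms}\label{sec:relations}

Let $\Gb=\G/\G_1$, with cobracket $\db$. In this section $E$ is either $F$ or $F(t)$, and $A\subset E^\times$ is a subgroup.

A \emph{letter} is a pair $(x,d)$ with $x\in A$ and $d\ge1$; its \emph{length} is $d$. Let $V(A)$ be the vector space on the letters, graded by length. For a word $w=(x_1,d_1)\cdots(x_k,d_k)$ of length $|w|=\sum d_i$ and for $m\ge1$, put
\[
T_m(w)=(-1)^{k+1}\Cor(0^m,1,0^{d_1-1},x_1,0^{d_2-1},x_1x_2,\dots,0^{d_k-1},x_1\cdots x_k),
\]
where $0^m$ denotes $m$ zeros. This element has weight $|w|+m$. Let $\Fil_\ell\subset\Gb(E)$ be spanned by all elements of weight at most $\ell$ and all $T_m(w)$ with $|w|\le\ell$. By scaling and cyclic invariance:
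\begin{equation}\label{run}
\begin{gathered}
\text{a correlator of weight $n$ with entries in $A\cup\{0\}$}\\
\text{and with $m$ consecutive zeros lies in $\Fil_{n-m}$.}
\end{gathered}
\end{equation}
The \emph{excess} of an element of $\gr_\ell\Gb(E)$ of weight $n$ is $n-\ell$. We write
\[
\gr\Gb(E)=\D\oplus\T,
\]
where $\D$ is the part of excess zero and $\T=\T(E,A)$ is the part of positive excess. Thus $\T$ is spanned by the classes of the $T_m(w)$.

\begin{lemma}\label{filtration}
The filtration is compatible with $\db$. In the quotient Lie coalgebra $\T=\gr\Gb(E)/\D$ we have
\[
\db T_m(w)=\sum_{w=w'w''}\ \sum_{m=m'+m''}T_{m'}(w')\wedge T_{m''}(w''),
\]
where $w',w''$ are nonempty and $m',m''\ge1$.
\end{lemma}

\begin{proof}
Apply \eqref{run} to the terms of \eqref{cobracket}. If a cut leaves the block $0^m$ in one factor, the term lies in $\Fil_{|w|}$, with the other factor counted in excess zero. If the cut passes through a vertex of the block, or through an interior edge of the block and a zero vertex, the term lies in $\Fil_{|w|-1}$. The remaining cuts pass through an interior edge of the block and a nonzero vertex. They give the stated sum.
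\end{proof}

Let $*$ be the quasi-shuffle product associated with the product of letters $(x,d)\circ(x',d')=(xx',d+d')$. Define
\[
\Psi(x,d)=2^{d-1}\sum_{y^2=x}(y,d),
\]
and let $\Psi$ act on words letter by letter. Relations like the following are well known for motivic and formal polylogarithms \cite{Gon01,Rud}; we need them in $\G$.

\begin{lemma}\label{relations}
In $\T$ we have $T_m(w*w')=0$ for nonempty words $w,w'$. We also have $T_m(\Psi w)=2^{-m}T_m(w)$, provided the square roots involved lie in $A$.
\end{lemma}

\begin{proof}
Write $T_m(w)=(-1)^{k+1}\Cor(0^m,b_0,\dots,b_\ell)$, and put
\[
J_m(w)=(-1)^k\bigl(\aBra{0^m,b_0,\dots,b_\ell}-\aBra{0^{m+1},b_0,\dots,b_{\ell-1}}\bigr).
\]
By \eqref{run}, it suffices to prove both relations for $qJ_m$ in $\G(\overline E)$.

The cobracket of $\aBra{a_1,\dots,a_{n+1}}-\aBra{a_0,\dots,a_n}$ is, up to sign, that of the iterated integral $I(a_0;a_1,\dots,a_n;a_{n+1})$ of \cite{Gon01}. Move the initial zeros by the shuffle relations. We find that, modulo constants and products and up to a sign depending on the weight, the symbol of $J_m(w)$ is that of the coefficient of $s^m$ in
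\[
\mathrm{Li}(w;s)=\sum_{0<\nu_1<\dots<\nu_k}\ \prod_{i=1}^k\frac{x_i^{\nu_i}}{(\nu_i+s)^{d_i}}.
\]
These series satisfy $\mathrm{Li}(w*w';s)=\mathrm{Li}(w;s)\,\mathrm{Li}(w';s)$ and $\mathrm{Li}(\Psi w;s)=\mathrm{Li}(w;s/2)$. So, for generic letters, both relations hold for symbols modulo constants.

By Proposition~\ref{line}, the error term is then constant as a function of the first letter of $w$, or of its square root. When this variable tends to $0$, so does $b_\ell$ in every word that occurs, and each $J_m$ specializes to zero by cyclic invariance. This proves the relations for generic letters. The general case follows by specializing one variable at a time.
\end{proof}

Hoffman's exponential \cite{Hof} is an isomorphism of graded Hopf algebras from $\Sh(V(A))$ to the quasi-shuffle algebra. It commutes with $\Psi$, since $\Psi$ is multiplicative for $\circ$. We put $\tau_m=T_m\circ\exp$.

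From now on we fix a weight $n\ge2$. Let $\T^\flat$ be the quotient of $\T$ by the components of length $\ell$ and excess greater than $n\ell$, for all $\ell$. It is a quotient Lie coalgebra, and it agrees with $\T$ in weights at most $n$. By Lemmas \ref{filtration} and \ref{relations}, the sum $\tau=\sum_{m\ge1}\tau_m$ defines a map of Lie coalgebras, graded by length,
\begin{equation}\label{tau}
\tau:\coLie(V(A))\to\T^\flat,\qquad\tau(\Psi^iw)=\sum_{m=1}^{n|w|}2^{-im}\tau_m(w).
\end{equation}
By the Vandermonde determinant, the $\tau(\Psi^iw)$ with $0\le i<n|w|$ span all the $\tau_m(w)$.

Over an algebraically closed field we always take $A=F^\times$. We write $P_n(F)=\HH^1(\Gb(F))_n$.

\begin{proposition}\label{cofree}
Over $F$ we have $\D=0$, and \eqref{tau} is surjective. Moreover $\HH^i(\Gb(F))_n=0$ for $i\ge2$, and $\gr P_n(F)=\HH^1(\T)_n$.
\end{proposition}

\begin{proof}
Any correlator can be translated so as to contain a zero, so $\D=0$ by \eqref{run}. All square roots exist, so $\tau$ is surjective. By Lemma~\ref{hopf}, $\HH^i(\T)_n=0$ for $i\ge2$. The other claims follow from the spectral sequence of the filtration.
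\end{proof}

\section{Comparison with motivic cohomology}

Let $\Lambda$ be a smooth algebra over a field. Consider the graded $E_\infty$-algebras
\[
N(\Lambda)=\bigoplus_{j\ge0}R\Gamma(\operatorname{Spec}\Lambda,\Q(j))[2j],\qquad\Nb=N\otimes_{\Sym N_1}\Q.
\]
In weight $j$, \emph{degree $i$} will mean homological degree $2j-i$. We have $\cot(\Nb)_j=\cot(N)_j$ for $j\ge2$, and we write $\mathrm{pr}$ for the projection to indecomposables.

The zero section of a vector bundle of rank $r$ gives a map from the unit to its Thom motive $\Q(r)[2r]$. The Thom isomorphisms are coherent, since $\Q(r)[2r]$ has a discrete space of automorphisms. Hence the Euler class is a map of graded $E_\infty$-algebras $R\to N$.

We need an equivariant refinement. The group $G=B\Lambda^\times$ acts on $R$ by tensor product and on the stack $B\Gm$ by translation. Taking the Euler class of $\mathcal E\otimes\mathcal O(1)$ gives an equivariant map $R\to N(B\Gm)=N[h]$. The target is $N\otimes_{\Sym N_1}\Sym(N[h]_1)$, and $N[h]_1/N_1=\Q h$. It therefore maps equivariantly to $\Nb[h]$ with the trivial action. We obtain a natural map
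\begin{equation}\label{chern}
\Rb\to\Nb[h],
\end{equation}
where $\Rb$ is the homotopy quotient of $R$ by $G$ in graded $E_\infty$-algebras. The class of the trivial line maps to $h$, and we denote it by $h$ as well.

Both sides of \eqref{chern} are augmented over $\Q[h]$. Their cotangent complexes at this augmentation are graded $\Q[h]$-modules, that is, filtered objects. For $R$, this object is the rational $K$-theory spectrum $\mathbf K$ of free modules with its rank filtration, whose graded pieces are the $\cot(R)_r$ (see \cite[Section 9]{KRS1}). For $\Rb$ it is thus $\Kb=\mathbf K_{hG}$, with a filtration $\Kb_{\le r}$ whose graded pieces are
\[
\cot(\Rb)_r=(\cot(R)_r)_{hG}.
\]
The first of these is $\Q h$. For a field $E$, Theorem~\ref{krs} shows that $\Kb/\Kb_{\le n-1}$ is $(2n-1)$-connective, with $\pi_{2n-1}=\G_n(E)$.

Setting $h=1$ in \eqref{chern} and taking the logarithm, we obtain a natural map of spectra
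\[
\gamma=(\gamma_j):\Kb\to\prod_{j\ge0}\Nb_j,
\]
where $\gamma_0$ is the rank.

\begin{lemma}\label{gamma}
For a field $E$, the map $\gamma$ is an equivalence.
\end{lemma}

\begin{proof}
Let $\mathcal U(N)$ be the rationalized spectrum of homogeneous units $h^r+\sum_{j\ge1}a_jh^{r-j}$, with $r\in\mathbb Z$ and $a_j\in N_j$. The total Chern class $\mathbf K\to\mathcal U(N)$ is $G$-equivariant. It is an equivalence, since the Chern character is one \cite{Blo,Lev}. We compute the homotopy orbits of $\mathcal U(N)$.

Put $S=\Sym N_1$, and let $x$ be the universal first Chern class on $G$. The map $C_*(G)\to\mathcal U(S)$ given by $h+x$ is an equivalence, because all the coefficients of $\log(1+x/h)$ are nonzero. So $\mathcal U(S)_{hG}=\Q$.

For a graded $S$-module $X$ in positive weights, put $M(X)=\bigoplus_jX_jh^{-j}$, with $G$ acting by $h\mapsto h+x$. We only consider modules for which $X_j$ is $j$-connective, so that this sum is also a product. The logarithm identifies $\mathcal U(N)/\mathcal U(S)$ with $M(N/S)$. It remains to see that $M(X)_{hG}\to X\otimes_S\Q$ is an equivalence. Both sides preserve colimits, so we may take $X$ free on one generator of weight $j\ge1$. Then $M(X)$ is free of rank one over $C_*(G)$, because all the coefficients of $(1+x/h)^{-j}$ are nonzero.
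\end{proof}

For fields we therefore have a natural map
\[
e:\Nb_n\xrightarrow{\gamma^{-1}}\Kb\to\Kb/\Kb_{\le n-1}\to\G_n[2n-1].
\]
We write $\im(e)\subset\G_n$ for its image on $\HH^1(\Nb_n)$.

\begin{lemma}\label{spread}
Let $F\subset F'$ be algebraically closed fields, and let $\xi$ be a sum of correlators over $F'$ which lies in $\im(e)$. Then $\xi$ spreads out over a finitely generated $F$-subalgebra of $F'$ in such a way that its values at all $F$-points lie in $\im(e)$.
\end{lemma}

\begin{proof}
The functor $\mathcal E(\Lambda)=\pi_{2n-1}\cot(\Rb(\Lambda))_n$ commutes with filtered colimits and equals $\G_n$ on fields. So the generic correlator $\Cor(0,x_1,\dots,x_n)$ extends to a class $\Cor'(x)$ in $\mathcal E$ over a dense open subset of $\mathbb A^n_\Q$.

We claim that $\Cor'(x)=\Cor(0,x)$ at all geometric points of a smaller dense open set $X_0$. The generic decomposition relation holds for $\Cor'$ on a dense open subset of $\mathbb A^n\times\mathbb A^n$. Let $x$ be a point of its first projection, and let $y$ be generic over $x$. In every term other than $\Cor'(x)$ the entries are algebraically independent over $\Q$, so $\Cor'=\Cor$ there. The claim follows by Lemma~\ref{inj}.

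Using decomposition relations with general $x$, we may write $\xi$ as a sum of correlators of points of $X_0$. By assumption $\xi$ is the image in $\mathcal E(F')$ of a class $z\in\pi_{2n-1}\Kb_{\le n}(F')$ with $\gamma_j(z)=0$ for $j\ne n$. Only $j\le2n-1$ matters on fields. The class $z$ and these finitely many equalities descend to a smooth $F$-subalgebra, and we evaluate them at its points.
\end{proof}

\emph{Until the end of Section~\ref{sec:proof}, we assume statement \textup{(i)} of Theorem~\ref{main}.} The vanishing then holds for all fields. Indeed, finitely generated fields embed in $\C$, and rational motivic cohomology injects under field extensions.

The minimal model of $N(E)$ now has generators in degrees at least $1$. Those of degree $1$ form the Lie coalgebra $L(E)$ of Bloch and Kriz \cite{BK}, with $L_1(E)=E^\times_\Q$. The map $\mathrm{pr}$ identifies $\HH^1(\Nb_n)$ with the primitive elements of weight $n$ in $L/L_1$. The Euler class induces a map of Lie coalgebras
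\[
\epsilon:\G(E)\to L(E),
\]
which is an isomorphism in weight one. Hence the symbol factors through $\epsilon$.

\begin{lemma}\label{psi}
The Euler class induces maps of graded $E_\infty$-algebras $C(\G)\to N$ and $\psi:C(\Gb)\to\Nb$, natural in the field. There is a natural homotopy $\epsilon\circ e\simeq\mathrm{pr}$ of maps $\Nb_n\to\cot(N)_n$.
\end{lemma}

\begin{proof}
By Theorem~\ref{krs}, the minimal model of $\Rb\otimes_{\Q[h]}\Q$ has generators in degrees at most $1$. Its quotient by those of degree at most $0$ is $C(\Gb)$. This quotient is obtained by attaching cells along classes of degree at most $0$. In positive weights $\Nb$ has no cohomology in these degrees, so the space of extensions of \eqref{chern} modulo $h$ to $C(\Gb)$ is contractible. The same argument applies to $R$ and $N$.

The logarithm is the identity on a square-zero extension. Hence $\mathrm{pr}\circ\gamma_n$ is a component of the map of cotangent complexes induced by \eqref{chern} at $h=1$. That map is filtered, the target being filtered by weight. So $\mathrm{pr}\circ\gamma_n$ factors naturally through $\Kb/\Kb_{\le n-1}$, and on $\cot(\Rb)_n$ it is induced by the Euler class. As $\cot(N)_n$ lies in degrees at least $1$, it factors further through $\G_n[2n-1]$, by the map $\epsilon$.
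\end{proof}

We define the natural transformation
\[
\rho=\mathrm{pr}-e\circ\psi:C(\Gb)_n\to\G_n[2n-1].
\]
By Lemma~\ref{psi}, $\epsilon\circ\rho$ is naturally null-homotopic. On $\HH^1$ we obtain a map $\rho:P_n(F)\to\G_n(F)$, whose values have zero symbol. Our aim is to prove that it vanishes. For this we need a relative version.

Let $\Omega$ be an algebraic closure of $F(t)$. We call a subfield $K\subset\Omega$ \emph{rational} if $K=F(u)$ for some $u\notin F$.

\begin{lemma}\label{relative}
For each rational $K$ there is a linear map
\[
\rho_K:\{\xi\in\G_n(\Omega)\mid\db\xi\in\Lambda^2\Gb(K)\}\to\G_n(\Omega)/\G_n(F)
\]
which vanishes on $\G_n(K)$ and is induced by $\rho$ on $P_n(\Omega)$. If $K\subset K'$ are rational, then $\rho_{K'}$ extends $\rho_K$.
\end{lemma}

\begin{proof}
Such a $\xi$ defines a class in $\HH^1$ of $C(\Gb(\Omega))_n/C(\Gb(K))_n$. By naturality, $\rho$ sends it to a class in $\G_n(\Omega)/\G_n(K)$. Let $\eta$ be a representative. Since $\epsilon\circ\rho$ is naturally null-homotopic, $\epsilon(\eta)$ comes from $L_n(K)$. So the symbol of $\eta$ lies in $\coLie(K^\times_\Q)$.

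By Proposition~\ref{line}(3), we can therefore choose $\eta$ with zero symbol in $\coLie(\Omega^\times_\Q/F^\times_\Q)$, and this choice is unique modulo $\G_n(F)$. Put $\rho_K(\xi)=\eta$. The stated properties follow from naturality and uniqueness.
\end{proof}

\section{Rigidity}\label{sec:rigidity}

For a rational field $K$ and $j\ge0$, let $A_j\subset K^\times$ be the group of $2^j$-th powers. It contains $F^\times$. We write $\Fil^j$, $\gr^j$, $\D^j$ and $\T^j$ for the objects of Section~\ref{sec:relations} attached to $A_j$, and call $j$ the \emph{level}. Lowering the level enlarges the filtration. Put $M=n^2$.

The natural surjection $\G(K)\to\D^j$ is a map of Lie coalgebras. By translation and \eqref{run}, it kills $\G(F)$. So $\D^j$ is a quotient of $W$, and it has cohomological dimension at most one by Lemma~\ref{hopf}.

\begin{lemma}\label{levels}
In weights at most $n$, the maps $\HH^i(\T^j)\to\HH^i(\T^{j-M})$ for $i\ge2$ and the map $\HH^3(\gr^j)\to\HH^3(\gr^{j-2M})$ are zero, whenever the levels are nonnegative.
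\end{lemma}

\begin{proof}
Put $V=V(A_{j-M})$. Let $B\subset\Sh(V)$ be the subalgebra generated by the $\Psi^aw$, where $0\le a<M$ and $w$ is a word of length at most $n$ over $A_j$. It is a Hopf subalgebra, so $B_+\subset B\otimes V$.

Let $H$ be the Hopf algebra of $(\T^{j-M})^\flat$ and let $H'\subset H$ be the image of $B$. By \eqref{tau}, the Lie coalgebra of $H'$ contains the image of the part of $\T^j$ of length at most $n$. It thus suffices to show that $\HH^i(H')\to\HH^i(H)$ is zero.

The $H'$-comodule $B$ is cofree, so $\HH^{i-1}(H';B/\Q)\to\HH^i(H')$ is onto. On the other hand, the map
\[
\HH^{i-1}(H';B/\Q)\to\HH^{i-1}(H;\Sh(V)/\Q)
\]
factors through $\HH^{i-1}(H';B\otimes V)=0$. This proves the first claim. The second follows by applying the first twice to the Hochschild--Serre sequence
\[
0\to\HH^1(\D^j;\HH^2(\T^j))\to\HH^3(\gr^j)\to\HH^0(\D^j;\HH^3(\T^j))\to0.\qedhere
\]
\end{proof}

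Choose a coordinate $t$ on $K$. For $b\in F$, let $\D_b^j\subset\D^j$ be spanned by the classes of the $\Cor(t,a_1,\dots,a_i,b)$, with $a_1,\dots,a_i\in F$.

\begin{lemma}\label{fox}
Every $2$-cocycle of $\gr^j$ which lies in $\D^j\otimes\T^j$ is a finite sum of $2$-cocycles, each lying in $\D^j_b\otimes\T^j$ for a single $b$.
\end{lemma}

\begin{proof}
Such cocycles are precisely the $1$-cocycles of $\D^j$ with coefficients in $Y=\HH^1(\T^j)$. If $H$ is the Hopf algebra of $\D^j$, the projection $H/\Q\to\D^j$ identifies the cotensor product $Y\mathbin{\square_H}(H/\Q)$ with the space of these $1$-cocycles.

The surjection $\Sh(\Q[F])\to H$ has a section as a map of graded left $H$-comodules, since the source is cofree. So $\Sh(\Q[F])/\Q\to H/\Q$ has one too, and it remains surjective after taking the cotensor product with $Y$. Finally, the left comodule $\Sh(\Q[F])/\Q$ is the direct sum over $b$ of the spans of the words ending in $b$.
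\end{proof}

\begin{proposition}\label{tree}
For $0\le k<n$, put $j_k=k(2n+1)M$. Let $K$ be rational and let $\omega\in\Fil^j_k\Lambda^2\Gb(K)$ be a cocycle of weight $n$.
\begin{enumerate}
\item If $j\ge j_k$ and the class of $\omega$ in $\gr_k^j$ lies in $\D^j\otimes\T^j$, then $\omega=\db\xi$ for some $\xi\in\Fil_{k-1}\G_n(\Omega)$ with $\rho_K(\xi)=0$.
\item If $j\ge j_k+M$, then $\omega=\db\xi$ for some $\xi\in\Fil_k\G_n(\Omega)$ with $\rho_K(\xi)=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
We argue by induction on $k$, for all rational $K$ at once. If $k\le1$, then $\omega=0$.

We first show that (1) implies (2). As $k<n$, the class of $\omega$ has no component in $\Lambda^2\D^j$. Its component in $\Lambda^2\T^j$ becomes a coboundary at level $j-M$, by Lemma~\ref{levels}. So there is $\xi_0\in\Fil_k^{j-M}\G_n(K)$ such that (1) applies to $\omega-\db\xi_0$. Since $\rho_K(\xi_0)=0$, (2) follows.

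We now deduce (1) from (2) for $k-1$. By Lemma~\ref{fox}, the class of $\omega$ is a finite sum of cocycles $\bar\omega_b\in\D_b^j\otimes\T^j$. Lift $\bar\omega_b$ to a cochain in $\Fil^j_k$. Its coboundary is a $3$-cocycle in $\Fil^j_{k-1}$. By Lemma~\ref{levels}, after lowering the level by $2M$ we can correct the lift by an element of $\Fil_{k-1}$, so that its coboundary lies in $\Fil_{k-2}$. After at most $n$ such steps we obtain, at level $j'=j-2nM$, a cocycle $\omega_b\in\Fil_k^{j'}\Lambda^2\Gb(K)$ whose class is the image of $\bar\omega_b$. The cocycle $\omega-\sum_b\omega_b$ lies in $\Fil^{j'}_{k-1}$, and $j'\ge j_{k-1}+M$. So (2) applies to it.

It remains to treat each $\omega_b$. Let
\[
K_b=F(u)\subset\Omega,\qquad u^{2^{j'}}=t-b.
\]
This field is again rational. In it, the correlator
\[
\Cor(t,a_1,\dots,a_i,b)=\Cor(t-b,a_1-b,\dots,a_i-b,0)
\]
has entries in $A_{j'}\cup\{0\}$ and contains a zero. By \eqref{run} it vanishes in $\D^{j'}(K_b)$. Hence $\omega_b\in\Fil^{j'}_{k-1}\Lambda^2\Gb(K_b)$. By (2) for $K_b$, we have $\omega_b=\db\xi_b$ with $\xi_b\in\Fil_{k-1}\G_n(\Omega)$ and $\rho_{K_b}(\xi_b)=0$. Since $\omega_b$ is defined over $K$, Lemma~\ref{relative} gives $\rho_K(\xi_b)=0$.
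\end{proof}

\begin{corollary}\label{rigid}
Let $\ell<n$ and $j\ge j_\ell$. Let $x\in\Fil^j_\ell\G_n(K)$ be an element whose class in $\T^j$ is primitive. Then there is $p\in P_n(\Omega)$ such that $p-x\in\Fil_{\ell-1}\G_n(\Omega)$ and $\rho(p)\in\G_n(F)$.
\end{corollary}

\begin{proof}
Apply Proposition~\ref{tree}(1) to $\omega=\db x$, and put $p=x-\xi$. Then $\rho_K(p)=0$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

Corollary~\ref{rigid} controls $\rho$ only at general members of a family. The following lemma will take care of the special ones.

\begin{lemma}\label{torus}
Let $g$ be a function on $(F^\times)^k$ with values in a $\Q$-vector space. Suppose that every coset of a subtorus has a dense open subset on which $g$ is constant, and that
\[
g(z)=2^a\sum_{y^2=z}g(y)
\]
for some $a\ge1$ and all $z$. Then $g=0$.
\end{lemma}

\begin{proof}
Let $Y$ be the Zariski closure of the support of $g$. Suppose that it is nonempty, of dimension $d$. The equation gives $Y\subset[2]Y$, so squaring permutes the components of dimension $d$. Choose a power $s>1$ of $2$ such that $[s]$ fixes each of them, and let $Z$ be one of them.

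The variety $[s]^{-1}Z$ has degree $s^{k-d}\deg Z$ in $\mathbb P^k$, and it is the union of the translates of $Z$ by the $s$-torsion points. So the stabilizer of $Z$ contains $s^d$ points of $s$-torsion. This holds for all powers of $s$, so $Z$ is a coset of a subtorus.

Let $\kappa$ be the general value of $g$ on $Z$. It is nonzero, since the support is dense in $Z$. For general $z\in Z$, the points $y\in Y$ with $y^s=z$ are $s^d$ general points of $Z$. Hence $\kappa=s^{a+d}\kappa$, a contradiction.
\end{proof}

\begin{theorem}\label{vanish}
For every algebraically closed field $F$, the map $\epsilon:\G_n(F)\to L_n(F)$ is injective, and $\psi:P_n(F)\to\HH^1(\Nb_n(F))$ is bijective.
\end{theorem}

\begin{proof}
We use induction on $n$, so that $\epsilon$ is injective in lower weights. For $z\in\HH^1(\Nb_n)$, the element $\epsilon e(z)=\mathrm{pr}(z)$ is primitive in $L/L_1$. Hence $e(z)\in P_n$. Moreover $\psi e(z)=z$, since both sides have the same image under $\mathrm{pr}$. Thus $\rho=1-e\psi$ is an endomorphism of $P_n$ which kills $\im(e)$. The kernel of $\epsilon$ lies in $P_n$ and is killed by $\psi$. It therefore suffices to prove that $\rho=0$.

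We show by induction on $\ell<n$ that $\rho$ vanishes on $P_n\cap\Fil_\ell$, for all algebraically closed fields. This is enough, as $\G_n=\Fil_{n-1}\G_n$. Put $V=V(F^\times)$, and let $\Ker\subset\Sh(V)$ be the subalgebra attached to \eqref{tau} by Lemma~\ref{hopf}. By Proposition~\ref{cofree} and the induction hypothesis, there is a linear map
\[
\lambda:(\Ker\otimes V)_\ell\to\G_n(F),\qquad\lambda(\chi)=\rho(p),
\]
where $p\in P_n(F)$ is any element congruent to $\tau_{n-\ell}(\chi)$ modulo $\Fil_{\ell-1}$. It vanishes on $\Ker_+$. By Lemma~\ref{hopf}, we have to show that $\lambda=0$.

\smallskip
\emph{Step 1: universal relations.} For any graded $\Q[\Psi]$-module $V'$, let $\T^0(V')$ be the quotient of $\coLie(V')$ obtained by killing, in each length $d$, the image of $\prod_{m=1}^{nd}(\Psi-2^{-m})$. Here $\Psi$ acts on all letters simultaneously. This is a quotient Lie coalgebra, because in the dual Lie algebra the eigenvalues multiply under the bracket. Let $\Ker^0(V')$ be the corresponding subalgebra of $\Sh(V')$. For $V'=V$ the map $\tau$ factors through $\T^0$, so $\Ker^0=\Ker^0(V)\subset\Ker$.

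Write $\phi\star\chi$ for the action of $\Sh(V)$ on $\Sh(V)\otimes V$ by multiplication in the first factor. We prove by induction on the length of $\phi$ that
\begin{equation}\label{claim}
\lambda(\phi\star\chi)=0\qquad\text{for }\phi\in\Ker,\ \chi\in\Ker^0\otimes V,\ |\phi|+|\chi|=\ell.
\end{equation}
Taking $\chi\in V$ then gives $\lambda=0$.

First let $\chi\in\Ker^0_+$. If $\phi=1$, then \eqref{claim} is clear. Otherwise write $\phi=\sum_v\phi_v\otimes v$, with $\phi_v\in\Ker$. The shuffle product of $\phi$ and $\chi$ lies in $\Ker_+$ and equals
\[
\phi\star\chi+\sum_v\phi_v\star(\chi\otimes v).
\]
So \eqref{claim} holds by induction. It follows that $\lambda(\phi\star\chi)$ depends only on the class of $\chi$ in $(\Ker^0\otimes V)/\Ker^0_+=\HH^1(\T^0(V))$.

\smallskip
\emph{Step 2: families on a torus.} The $\Q[\Psi]$-module $V$ is torsion-free. Indeed, $\Psi$ doubles the size of supports, so for $v\ne0$ the support of $\Psi^iv$ is larger than those of $v,\dots,\Psi^{i-1}v$ together. Hence $\chi$ comes from a free submodule $\Q[\Psi]\otimes X$.

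As a functor of the graded vector space $X$, the space $\Ker^0(V')\otimes V'$ for $V'=\Q[\Psi]\otimes X$ is a subfunctor of a sum of tensor powers. By polarization, it is spanned by specializations of elements which are multilinear in free generators. We may thus assume that $\chi$ is a value of a family
\[
\chi(z)\in\Ker^0\otimes V,\qquad z\in(F^\times)^k,
\]
obtained by substituting the letters $(z_1,d_1),\dots,(z_k,d_k)$ in such a multilinear element. Applying polynomials in $\Psi$, we may also assume that the class of that element in $\T^0$ is an eigenvector of $\Psi$, with eigenvalue $2^{-m}$ for some $m\ge1$.

Put $g(z)=\lambda(\phi\star\chi(z))$. We have $\Psi\chi(z)=2^{|\chi|-k}\sum_{y^2=z}\chi(y)$. So Step 1 gives
\[
g(z)=2^{m+|\chi|-k}\sum_{y^2=z}g(y),\qquad m+|\chi|-k\ge1.
\]

\smallskip
\emph{Step 3: constancy.} Let $Z$ be a coset of a subtorus, with multiplicative coordinates $t_1,\dots,t_d$. Let $F'$ be an algebraic closure of $F(Z)$, and let $x\in\Fil_\ell\G_n(F')$ be the element $\tau_{n-\ell}(\phi\star\chi(z))$ at the generic point $z$ of $Z$. Choose $p\in P_n(F')$ congruent to $x$ modulo $\Fil_{\ell-1}$. The element $\kappa=\rho(p)$ does not depend on this choice.

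Let $F_i\subset F'$ be the algebraic closure of the field generated over $F$ by the coordinates other than $t_i$. The fact that the class of $x$ is primitive follows from relations in $\T(F,F^\times)$ and finitely many instances of Lemma~\ref{relations}. All the letters involved are constants times monomials in $2$-power roots of the $t_j$. Hence, if $K=F_i(t_i^{1/2^s})$ with $s$ large, these letters lie in $A_{j_\ell}$, and the class of $x$ is primitive in $\T^{j_\ell}(K)$. Corollary~\ref{rigid}, applied over $F_i$, gives $\kappa\in\G_n(F_i)$. This holds for every $i$, so $\kappa\in\G_n(F)$ by Lemma~\ref{inj}.

Now $p$ is primitive, $p-x\in\Fil_{\ell-1}$, and $p-\kappa\in\im(e)$. These three facts spread out, the last one by Lemma~\ref{spread}. Therefore $g(z)=\rho(\kappa)$ on a dense open subset of $Z$. By Lemma~\ref{torus}, $g=0$. This proves \eqref{claim}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
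Clearly (ii) implies (i). Assume (i). We show by induction on $n$ that
\[
\psi_n:C(\Gb(F))_n\to\Nb_n(F)
\]
is an equivalence. Neither side has cohomology in degrees at most $0$, and degree $1$ is Theorem~\ref{vanish}. Let $i\ge2$. The source has no cohomology in degree $i$, by Proposition~\ref{cofree}. So $\HH^i(\Nb_n)$ injects into $\HH^i$ of the cone of $\psi_n$.

Since $\psi$ is an equivalence in lower weights, this cone is also the cone of the induced map on indecomposables. The injection therefore factors through $\mathrm{pr}:\HH^i(\Nb_n)\to\HH^i(\cot(N)_n)$. By Lemma~\ref{psi}, $\mathrm{pr}$ factors through $\G_n[2n-1]$, which lies in degree $1$. Hence $\HH^i(\Nb_n)=0$.

Thus $\psi$ is an equivalence. It follows that $C(\G(F))\to N(F)$ induces an equivalence on indecomposables in weights at least $2$. It does so in weight one as well, so it is an equivalence.
\end{proof}

\section{Mixed Tate motives and hyperplane arrangements}

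\begin{proof}[Proof of Corollary~\ref{cor}]
The formula for $K_m(F)_\Q$ follows from Theorem~\ref{main} and the Chern character. The triangulated category of Tate motives over $F$ is that of perfect graded modules over $N(F)\simeq C(\G(F))$. By \cite[Part IV]{KM}, this is the bounded derived category of finite-dimensional graded $\G(F)$-comodules, and the comodules correspond to the iterated extensions of the objects $\Q(n)$.
\end{proof}

We can now fill in the coefficient ring in the presentation of \cite{Peng}.

\begin{corollary}
Assume statement \textup{(i)} of Theorem~\ref{main}. Let $U\subset\mathbb A^N_F$ be the complement of finitely many hyperplanes. Then the total Milnor--Witt motivic cohomology $\HMW(U)\otimes\Q$ is the graded-commutative algebra over $\HH^*(\G(F))$ generated by classes $(f)$ of bidegree $(1,1)$, for $f\in\Gm(U)$, subject to the relations
\begin{enumerate}
\item $(f)=\Cor(0,f)$, if $f\in F^\times$;
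\item $(fg)=(f)+(g)$;
\item $(f_1)\cdots(f_k)=0$, if $f_1+\dots+f_k=1$.
\end{enumerate}
\end{corollary}

\begin{proof}
Since $-1$ is a square in $F$, rational Milnor--Witt motivic cohomology agrees with rational motivic cohomology on smooth $F$-schemes \cite{MW}. The classes $\eta$ and $[-1]$ vanish rationally. The result follows from \cite[Theorem 1.1]{Peng} and Theorem~\ref{main}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Peng} K. Peng, \emph{Milnor-Witt motivic cohomology of complements of hyperplane arrangements}, arXiv preprint, 2020.

\bibitem{Cha} A. Chatzistamatiou, \emph{Motivic cohomology of the complement of hyperplane arrangements}, Duke Math. J. 138 (2007).

\bibitem{BGSV} A. Beilinson, A. Goncharov, V. Schechtman, A. Varchenko, \emph{Projective geometry and $K$-theory}, Leningrad Math. J. 2 (1991).

\bibitem{Gon95} A. Goncharov, \emph{Geometry of configurations, polylogarithms, and motivic cohomology}, Adv. Math. 114 (1995).

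\bibitem{KRS1} A. Kupers, D. Rudenko, I. Sierra, \emph{The Goncharov Lie coalgebra of a field}, arXiv:2606.23863.

\bibitem{Sus} A. Suslin, \emph{$K_3$ of a field, and the Bloch group}, Trudy Mat. Inst. Steklov. 183 (1990).

\bibitem{Bol} V. Bolbachan, \emph{On Goncharov's conjecture in next to Milnor degree}, arXiv preprint, 2024.

\bibitem{KRS2} A. Kupers, D. Rudenko, I. Sierra, \emph{Mixed Tate motives over number fields}, arXiv:2608.26392.

\bibitem{GKRW} S. Galatius, A. Kupers, O. Randal-Williams, \emph{$E_\infty$-cells and general linear groups of infinite fields}, Duke Math. J. (2025).

\bibitem{Woj} Z. Wojtkowiak, \emph{Functional equations of iterated integrals with regular singularities}, Nagoya Math. J. 142 (1996).

\bibitem{CGRR} S. Charlton, H. Gangl, D. Radchenko, D. Rudenko, \emph{On the Goncharov depth conjecture and polylogarithms of depth two}, Selecta Math. 30 (2024).

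\bibitem{CRR} S. Charlton, D. Radchenko, D. Rudenko, \emph{Multiple polylogarithms and the Steinberg module}, arXiv:2505.02202.

\bibitem{Gon19} A. Goncharov, \emph{Hodge correlators}, J. Reine Angew. Math. 748 (2019).

\bibitem{CMRR} S. Charlton, A. Matveiakin, D. Radchenko, D. Rudenko, \emph{The Hopf algebra of formal multiple polylogarithms}, arXiv preprint, 2024.

\bibitem{MM} J. Milnor, J. Moore, \emph{On the structure of Hopf algebras}, Ann. of Math. 81 (1965).

\bibitem{Gon01} A. Goncharov, \emph{Multiple polylogarithms and mixed Tate motives}, arXiv:math/0103059.

\bibitem{Rud} D. Rudenko, \emph{On the Goncharov depth conjecture and a formula for volumes of orthoschemes}, J. Amer. Math. Soc. 36 (2023).

\bibitem{Hof} M. Hoffman, \emph{Quasi-shuffle products}, J. Algebraic Combin. 11 (2000).

\bibitem{Blo} S. Bloch, \emph{Algebraic cycles and higher $K$-theory}, Adv. Math. 61 (1986).

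\bibitem{Lev} M. Levine, \emph{Bloch's higher Chow groups revisited}, Ast\'erisque 226 (1994).

\bibitem{BK} S. Bloch, I. Kriz, \emph{Mixed Tate motives}, Ann. of Math. 140 (1994).

\bibitem{KM} I. Kriz, J. P. May, \emph{Operads, algebras, modules and motives}, Ast\'erisque 233 (1995).

\bibitem{MW} T. Bachmann, B. Calm\`es, F. D\'eglise, J. Fasel, P. A. {\O}stv{\ae}r, \emph{Milnor-Witt motives}, Mem. Amer. Math. Soc. (2025).

\end{thebibliography}

\end{document}
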